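\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{{\rm e}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmbis}{Theorem \ref{main}'}
\numberwithin{equation}{section}

\title{Moat growth and the epidemic threshold on sparse spatial random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the SIS epidemic (contact process) on a Poisson point process of intensity $\gamma$ in $\R^n$, $n\ge2$, with transmission rates $\lambda\e^{-\|x-y\|}$. We prove that $\gamma^{1/n}\log\lambda_c(\gamma)$ converges as $\gamma\to0$, and we identify the limit. It is the explosion threshold of a deterministic growth of balls around the points, and it lies strictly below the percolation distance. The growth is a geometric form of the strong disorder renormalization group. We show that it gives the exact exponential order of extinction times on every generic finite network. The main tool is an upper bound that is uniform in the size of the network. The result extends to the contact process on $\Z^n$ with strongly disordered i.i.d.\ rates.
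\end{abstract}

\maketitle

\section{Introduction and main results}

Place sites at the points of a Poisson process of intensity $\gamma$ on $\R^n$, with $n\ge2$. Each site is healthy or infected. An infected site $x$ recovers at rate $1$ and infects any other site $y$ at rate $\lambda\e^{-\|x-y\|}$. The aim of this paper is to find the value of $\lambda$ at which the epidemic starts to persist when the sites are sparse.

Bansaye and Salvi \cite{BS} proposed this weighted graph as a model for a network of farms. They described the early stage of an epidemic, using a branching approximation in which motion is much faster than infection. They pointed to nonlinear mechanisms and to less separated scales as the next problems. Here we take the simplest nonlinear epidemic on the same graph, in which only the status of each site is recorded, and we speed up no rate. In ecology this is the stochastic version of the spatially realistic Levins model \cite{HO}.

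Two natural guesses for the threshold fail. The branching approximation survives for every $\lambda>0$, because there are arbitrarily dense groups of sites. The percolation argument of \cite{AHL}, which describes transport on such graphs, suggests $\log\lambda_c\sim r_c\gamma^{-1/n}$, where $r_c$ is the critical connection distance of continuum percolation at unit intensity. It ignores the fact that nearby sites reinfect each other. A group of sites can keep the infection long enough to cross a weak link, two groups can then sustain each other, and this repeats at all scales. We determine the exact effect of this mechanism on the exponential order of $\lambda_c$.

\subsection{Model and main results}
Call $\lambda_c(\gamma)$ the infimum of the $\lambda$ for which, given the sites, the infection started from some site survives forever with positive probability. By ergodicity it is deterministic. Put $\beta=\gamma^{-1/n}$ and $\lambda=\e^{\beta\ell}$. After rescaling space and time, the sites form a Poisson process $V$ of intensity $1$, and the transmission and recovery rates are
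\begin{equation}\label{rates}
w_{xy}=\e^{-\beta d_{xy}},\qquad \delta=\e^{-\beta\ell},
\end{equation}
with $d_{xy}=\|x-y\|$.

A \emph{network} is a finite set $S$ with symmetric lengths $d_{xy}\in(0,\infty]$. Given a \emph{budget} $\ell>0$, the \emph{moat growth} on $S$ is the following evolution in a time variable $\theta\ge0$.
\begin{itemize}
\item At time $0$, each $x\in S$ has radius $R_x(0)=0$ and forms its own cluster, with reserve $\ell/2$.
\item A cluster $K$ is \emph{active} if its reserve $b_K(\theta)$ is positive, and \emph{dead} otherwise. In an active cluster all radii increase at unit speed and the reserve decreases at unit speed. A dead cluster does not change.
\item When $R_x(\theta)+R_y(\theta)=d_{xy}$ for $x,y$ in different clusters, the two clusters merge and their reserves are added.
\end{itemize}
Write $R_x=R_x^S(\ell)$ for the final radii and $\Theta$ for the time at which the growth stops. Every active cluster contains a point that has never stopped growing, so $\Theta=\max_xR_x$.

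We call the network \emph{generic} if $\ell$ and the finite lengths are linearly independent over $\mathbb Q$. In that case a merging never coincides with another merging or with a death. Indeed, its time is a rational combination of $\ell$ and the lengths in which the new edge has a nonzero coefficient. For fixed $\ell$, all finite subsets of $V$ are a.s.\ generic. Define
\[
\bar R_x(\ell)=\sup\{R^S_x(\ell):\,x\in S\subset V,\ S\text{ finite}\},\qquad
\ell_c=\sup\{\ell:\ \text{a.s. }\bar R_x(\ell)<\infty\ \ \forall x\in V\}.
\]

\begin{thm}\label{main}
For every $n\ge2$,
\[
\lim_{\gamma\to0}\gamma^{1/n}\log\lambda_c(\gamma)=\ell_c,\qquad\text{and}\qquad 0<\ell_c<r_c .
\]
\end{thm}

Thus, for $\ell_c<\ell<r_c$ and small $\gamma$, the epidemic persists even though the links that are faster than recovery form only finite components.

The second result explains the role of the moat growth. For the process on a network, let $\tau$ be the extinction time when all sites start infected. Let $G(x,x)$ be the expected total time that $x$ spends infected when only $x$ starts infected.

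\begin{thm}\label{finite}
Consider the rates \eqref{rates} on a generic network. As $\beta\to\infty$,
\[
\frac1{2\beta}\log E[\tau]\to\Theta,\qquad \frac1{2\beta}\log G(x,x)\to R_x\quad\text{for all }x\in S .
\]
Moreover, $P(\tau\le\e^{2\beta\theta})\to0$ for every $\theta<\Theta$.
\end{thm}

\subsection{State of the art, techniques and structure of the paper}
Conditions for survival and for extinction of contact processes in a random environment go back to \cite{BDS,L92,K94}. The closest rigorous work is that of M\'enard and Singh \cite{MS}. They introduced cumulative merging to describe groups of sites that sustain each other, and deduced that $\lambda_c>0$ on random geometric graphs. A recent general comparison with percolation is in \cite{JLM}. These results bound the threshold from one side. We know of no earlier matching bounds in a strong disorder limit for $n\ge2$.

In physics the problem is treated by the strong disorder renormalization group \cite{MDH,F95}, which was applied to the contact process in \cite{HIV}; see \cite{VFM} for simulations. It repeatedly removes the largest rate. A fast link merges two sites into one with recovery rate $\delta_1\delta_2/w$. A fast recovery removes a site and creates links of rate $w_1w_2/\delta$. The moat growth is not a new algorithm. It is a way of writing these rules, close to the implementation of Kov\'acs and Igl\'oi \cite{KI}, and it is also the growth phase of the prize-collecting Steiner tree algorithm of Goemans and Williamson \cite{GW}. The proofs do not use these identifications. What is new here is the proof that this procedure gives the true asymptotics of the epidemic, including its critical point.

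\begin{description}
\item[Section \ref{sec:upper}] We bound survival probabilities in terms of the radii, uniformly in the network. As in \cite{K94}, Harris' inequality is used to extinguish several regions at once. The main difficulty is that a cluster may absorb arbitrarily many dead points. We therefore extinguish only a set of live points, and control the other points by a linear inequality that merging preserves without loss.
\item[Section \ref{sec:finite}] We prove matching lower bounds, and hence Theorem \ref{finite}.
\item[Section \ref{sec:moats}] We study the growth itself. The key fact is that shortening all edges produces a gain proportional to distance.
\item[Section \ref{sec:main}] We prove Theorem \ref{main}. For extinction, dense groups of points are traded for a small increase of the intensity. For survival, the gain is collected along a long curve folded into a box.
\item[Section \ref{sec:ext}] We treat $\Z^n$ with random rates and list open problems.
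\end{description}

\subsection{Notation}
We use the graphical construction \cite{L99}, with time in $\R$. There are arrows from $x$ to $y$ at rate $w_{xy}$ and recovery marks at rate $\delta$. We write $(x,r)\to(y,t)$ if an infection path, with finitely many arrows, joins the two points. A path \emph{crosses} a time interval if it is defined on all of it. We set
\[
p_x(t)=P\big((x,0)\to S\times\{t\}\big)=P\big(S\times\{0\}\to(x,t)\big).
\]
The equality is self-duality, which also shows that $P((x,0)\to(y,t))$ is symmetric in $x,y$.

An event is increasing if it is preserved by adding arrows and removing marks. We use the Harris and BK inequalities \cite{BG,L99}. First moment bounds are obtained by cutting a path at an arrow and applying the Mecke formula; the two pieces lie in disjoint time intervals. If $X$ counts the arrows that satisfy an increasing condition, then
\begin{equation}\label{avoid}
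P(X=0)\ge\e^{-E[X]}.
\end{equation}
To see this, split time into short intervals, apply Harris' inequality, and let the mesh go to $0$.

\section{A uniform upper bound}\label{sec:upper}

\subsection{Statement}
Run the moat growth on a generic network $S$ with budget $\ell$. Consider a contact process with arbitrary symmetric rates $w_{xy}$ on another finite set $U$, and a map $\pi:U\to S$. Points of $U$ inherit clusters, reserves, radii and lengths from their images, and we view clusters as subsets of $U$. Fix $s\in(0,1/10)$ and $\theta_0\in(0,\ell/2)$, and put
\[
\eta=s\theta_0/40,\qquad\theta_k=\theta_0+k\eta,\qquad\beta_j=(1-js)\beta .
\]
We make two assumptions on the clusters at time $\theta_0$.
\begin{itemize}
\item[(H1)] For $x,y$ in different clusters, $w_{xy}\le\epsilon_{xy}\e^{-\beta_1(d_{xy}+2\eta)}$. Here $\epsilon$ is symmetric, and $\sum_{y\notin K}\epsilon_{xy}\le1/2$ for each cluster $K$ and each $x\in K$.
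\item[(H2)] For each cluster $K$, the process restricted to $K$ and started from $K$ is extinct at time $1$ with probability at least $\exp(|K|-2\beta_3b_K(\theta_0))$.
\end{itemize}

\begin{prop}\label{uniform}
There is $\beta_*=\beta_*(s,\theta_0)$ such that, for $\beta\ge\beta_*$, (H1) and (H2) imply
\[
p_x\big(\e^{2\beta_1\theta_k}\big)\le3\,\e^{\beta_1(R_x(\theta_k)-\theta_k)}\qquad\text{for all }x\in U,\ k\ge0 .
\]
\end{prop}

\subsection{The induction hypothesis}
Put
\[
t_k=\e^{2\beta_2\theta_k},\quad\Phi_k=\e^{\beta_1\theta_k},\quad\phi_k(x)=\e^{\beta_1R_x(\theta_k)},\quad\omega_k=\e^{-s\beta\theta_k},\quad\kappa=\frac{t_{k+1}}{t_k},\quad q_*=\e^{-2\beta_3\eta}.
\]
Then $t_k=\omega_k^2\Phi_k^2$, $\kappa\le\omega_k^{-1/20}$ and $\kappa q_*=(\omega_k/\omega_{k+1})^2=\e^{2s\beta\eta}$. These relations make all the inequalities below valid for large $\beta$, uniformly in $k$.

We construct sets of \emph{live} points $U=A_0\supset A_1\supset\cdots$ such that $R_x(\theta_k)=\theta_k$ on $A_k$. Let $K$ be a cluster at time $\theta_k$, and write $A=A_k\cap K$ and $a=|A|$. All paths in the following definitions stay in $K$.

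An \emph{excursion} is a path from $A$ to $A$ that avoids $A$ in between. A single arrow between live points is an excursion. An excursion \emph{covers} an interval if it starts before it and ends after it. Set
\begin{align*}
q_K(t)&=P\big(\text{no path from }A\times(-\infty,0]\text{ to }A\times[t,\infty)\big),\\
\cE_K(r)&=-\log P\big(\text{no excursion covers }[0,r]\big),\\
G_K(x,y)&=\int_0^\infty\e^{r/t_k}P\big((x,0)\to(y,r)\text{ in }K\setminus A\big)\,{\rm d}r .
\end{align*}
The matrix $G_K$ is symmetric and vanishes if $x$ or $y$ is live. Let
\[
N_K=\mathbf 1_A+G_Kw\mathbf 1_A,\qquad m_K(x)=\tfrac12+\sum_{y\notin K}\epsilon_{xy}\le1 .
\]
Thus $N_K(x)$ bounds the probability of reaching $A$ from $x$. With $\langle\cdot,\cdot\rangle$ the usual scalar product, the induction hypothesis is that every $K$ satisfies
\begin{align}
&G_K(m_K/\phi_k)+\Phi_kN_K\le\phi_k\quad\text{on }K,\tag{I1}\\
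&\Phi_k\langle m_K/\phi_k,N_K\rangle\le a,\tag{I2}\\
&-\log q_K(t_k)+a\omega_k\le2\beta_3b_K(\theta_k),\tag{I3}\\
&\cE_K(r)\le2a\omega_k^2\,\e^{-r/t_k}\quad\text{for }r\ge t_k.\tag{I4}
\end{align}
For $k=0$ all points are live and have radius $\theta_0$. Then (I1), (I2) and (I4) are immediate, and (I3) follows from (H2).

\subsection{Proof of Proposition \ref{uniform}}
Assume (I1)--(I4) at step $k$. From now on we use $t_{k+1}$ instead of $t_k$ in the definitions of $G_K$ and $N_K$. This decreases them, so (I1) and (I2) still hold. We \emph{release} a cluster $K$ with $a\ge1$ if
\[
q_K(t_k)\ge q_*/2\qquad\text{and}\qquad a\omega_k\le\beta^2 .
\]
The set $A_{k+1}$ is obtained from $A_k$ by removing the points of the released clusters.

\smallskip\noindent\emph{Step 1: longer times.}
Divide $[0,3jt_k]$ into $j$ triples of windows of length $t_k$. Suppose that no excursion covers the first or the third window of any triple. Then a path as in the definition of $q_K(3jt_k)$ contains, in each triple, a path from $A$ in the first window to $A$ in the third. These $j$ events are independent, and each has probability at most $1-q$, where $q=q_K(t_k)$. By Harris' inequality,
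\begin{equation}\label{extend}
q_K(3jt_k)\ge\big(1-(1-q)^j\big)\,\e^{-2j\cE_K(t_k)} .
\end{equation}
We claim that a cluster with $a\ge1$ that is not released satisfies
\begin{equation}\label{kept}
-\log q_K(t_{k+1})+a\omega_k/2\le2\beta_3\big(b_K(\theta_k)-\eta\big).
\end{equation}
Take $j=\lfloor\kappa/3\rfloor\ge2/q_*$. Then $2j\cE_K(t_k)\le a\omega_k/8$ by (I4), and $1-(1-q)^j\ge\frac12\min(1,jq)$. If $q<q_*/2$, this is at least $q/q_*$, and (I3) gives \eqref{kept}. Otherwise it is at least $1/2$, and $a\omega_k>\beta^2$. Then $\frac38a\omega_k\ge2\beta_3\eta+\log2$, and (I3) again gives \eqref{kept}.

\smallskip\noindent\emph{Step 2: released clusters.}
Let $K$ be released. Take $j=\lceil\beta/q_*\rceil$ and $h=3jt_k$, so that $h\le t_{k+1}/30$. Put $f(2)=1-q_K(h)$ and $f(i)=\cE_K((i-2)h)$ for $i\ge3$. By \eqref{extend} and (I4),
\[
f(2)\le\e^{-\beta/2}+4\kappa\beta^2\omega_k,\qquad f(i)\le2\beta^2\omega_k\e^{-3j(i-2)}\quad(i\ge3).
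\]
Hence $\sum_{i\ge2}f(i)\e^i\le1/2$.

Consider a path from $A\times\{0\}$ to $A\times\{r\}$, and the time blocks $[ih,(i+1)h)$. Let $i_0=0$. As long as possible, let $i_{l+1}$ be the first index at least $i_l+2$ of a block in which the path visits $A$. The last index is at least $r/h-2$. Cut the path at one visit to $A$ in each selected block. If $i_{l+1}-i_l=2$, the corresponding piece joins $A$ to $A$ across a whole block. If $i_{l+1}-i_l=i\ge3$, it contains an excursion covering $i-2$ blocks. The pieces occur disjointly, so the BK inequality bounds the probability of a given sequence of indices by $\prod_lf(i_{l+1}-i_l)$. Summing over sequences,
\[
P\big(A\times\{0\}\to A\times\{r\}\big)\le2\e^{2-r/h}.
\]
Therefore $T:=\int_0^\infty\e^{r/t_{k+1}}P(A\times\{0\}\to A\times\{r\})\,{\rm d}r\le t_{k+1}$, and $Ta\le\kappa\beta^2\omega_k\Phi_k^2\le\Phi_k^2$.

Let $G'_K$ be the matrix defined with no live points. Cutting a path at its first and last visits to $A$ gives $G'_K(x,y)\le G_K(x,y)+TN_K(x)N_K(y)$. By (I2) and (I1),
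\[
G'_K(m_K/\phi_k)\le G_K(m_K/\phi_k)+\frac{Ta}{\Phi_k}N_K\le\phi_k .
\]
So (I1) and (I2) hold for $K$ with an empty live set.

\smallskip\noindent\emph{Step 3: growth.}
On each cluster $K$ of time $\theta_k$, the ratio $\phi_{k+1}/\phi_k$ is a constant, at least $1$. If $K$ still has live points, then $b_K(\theta_k)>\eta$ by \eqref{kept}. Its points then grow throughout $[\theta_k,\theta_{k+1}]$, and the constant is $\Phi_{k+1}/\Phi_k$. If $K$ has no live points, then $N_K=0$. In both cases (I1) and (I2) hold with $\phi:=\phi_{k+1}$ and $\Phi:=\Phi_{k+1}$.

\smallskip\noindent\emph{Step 4: merging.}
Let $K$ be a cluster at time $\theta_{k+1}$. It is a union of clusters $K_i$ of time $\theta_k$. Let $a$ be its number of live points. Call an arrow \emph{foreign} if it joins two different $K_i$, and let $W$ be the matrix of the rates of such arrows. Let $G_0,N_0,m_0$ be given on each $K_i$ by $G_{K_i},N_{K_i},m_{K_i}$.

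For $x,y$ in different $K_i$ we have $R_x(\theta_{k+1})+R_y(\theta_{k+1})\le d_{xy}+2\eta$. By (H1), $w_{xy}\phi(x)\phi(y)\le\epsilon_{xy}$, whence
\begin{equation}\label{schur}
W\phi+m_K/\phi\le m_0/\phi .
\end{equation}
Cutting paths at their foreign arrows gives
\[
G_K\le\sum_{j\ge0}(G_0W)^jG_0,\qquad N_K\le\sum_{j\ge0}(G_0W)^jN_0,\qquad N_K\le N_0+G_KWN_0 .
\]
By (I1) for the $K_i$ and \eqref{schur}, $G_0(m_K/\phi)+\Phi N_0\le\phi-G_0W\phi$. Apply $(G_0W)^j$ and sum over $j$. The right side telescopes, and we obtain (I1) for $K$. Using this, the symmetry of $G_K$ and \eqref{schur},
\[
\langle m_K/\phi,N_K\rangle\le\langle m_K/\phi+W\phi,N_0\rangle\le\langle m_0/\phi,N_0\rangle\le a/\Phi ,
\]
which is (I2).

Call an excursion foreign if it uses a foreign arrow. Fix $r\in\R$, and let $X_r$ count the arrows that are the first foreign arrow of an excursion starting before time $0$ and ending after time $r$. For an excursion of duration $D$, the admissible starting times have measure $(D-r)^+\le t_{k+1}\e^{(D-r)/t_{k+1}}$. Since $N_K\le\phi/\Phi$,
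\begin{equation}\label{foreign}
E[X_r]\le t_{k+1}\e^{-r/t_{k+1}}\langle N_0,WN_K\rangle\le t_{k+1}\e^{-r/t_{k+1}}\frac a{\Phi^2}=a\omega_{k+1}^2\e^{-r/t_{k+1}} .
\end{equation}
By \eqref{avoid} and Harris' inequality, $\cE_K(r)\le\sum_i\cE_{K_i}(r)+E[X_r]$, where the sum runs over the $K_i$ that keep live points. For $r\ge t_{k+1}$ we have $2\omega_k^2\e^{-r/t_k}\le\omega_{k+1}^2\e^{-r/t_{k+1}}$. This gives (I4).

Suppose that no foreign excursion starts before $t_{k+1}$ and ends after $0$. Take a path as in the definition of $q_K(t_{k+1})$. From its last live point before time $0$ to its first live point after $t_{k+1}$, it stays in a single $K_i$. So Harris' inequality, \eqref{avoid} and \eqref{foreign} with $r=-t_{k+1}$ yield
\[
-\log q_K(t_{k+1})\le-\sum_i\log q_{K_i}(t_{k+1})+\e\,a\,\omega_{k+1}^2 .
\]
The rules of the growth imply $b_K(\theta_{k+1})\ge\sum_i(b_{K_i}(\theta_k)-\eta)^+$. Also $\e\,\omega_{k+1}^2+\omega_{k+1}\le\omega_k/2$. Summing \eqref{kept} over $i$ gives (I3). The induction is complete.

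\smallskip\noindent\emph{Conclusion.}
The proof of (I1) in Step 4 also applies to the union $U$ of all clusters of time $\theta_k$, with $\phi_k$ in place of $\phi$ and $m_U=1/2$. It gives $G_U(1/(2\phi_k))+\Phi_kN_U\le\phi_k$. Hence the infection from $x$ reaches $A_k$ with probability at most $\phi_k(x)/\Phi_k$. As $\phi_k\le\Phi_k$, it survives up to time $t$ outside $A_k$ with probability at most
\[
t^{-1}\sum_yG_U(x,y)\le2\Phi_k\phi_k(x)/t .
\]
Take $t=\Phi_k^2$. \qed

\section{Proof of Theorem \ref{finite}}\label{sec:finite}

In this section the network is fixed and generic, the rates are \eqref{rates}, and $t(\theta)=\e^{2\beta\theta}$. A probability is \emph{negligible} if it is $o(\e^{-M\beta})$ for every $M$.

\subsection{Upper bounds}
Apply Proposition \ref{uniform} with $U=S$, using the growth with a budget $\ell^+$ slightly larger than $\ell$. If $s$ and $\theta_0$ are small, the clusters at time $\theta_0$ are singletons, and (H1), (H2) hold for large $\beta$. By genericity, the sequence of mergings does not change as $\ell^+\downarrow\ell$, so the radii converge. Letting also $s,\theta_0\downarrow0$, we get
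\begin{equation}\label{up}
p_x(t(\theta))\le\e^{\beta(R_x(\theta)-\theta)+o(\beta)}\qquad\text{for all }\theta\ge0 .
\end{equation}
The functions $p_x$ and $R_x$ are monotone, and $P((x,0)\to(x,r))\le p_x(r/2)^2$. Splitting the range of $\theta$ into finitely many short intervals therefore gives
\begin{equation}\label{upG}
\int_0^{2t(\theta)}P\big((x,0)\to(x,r)\big)\,{\rm d}r\le\e^{2\beta R_x(\theta)+o(\beta)} .
\end{equation}
For $\theta>\Theta$, \eqref{up} shows that $P(\tau>t(\theta))\to0$. Then $P(\tau>jt(\theta))\le2^{-j}$ for all $j$ and large $\beta$. Together with \eqref{upG}, this proves the upper bounds on $E[\tau]$ and $G(x,x)$.

\subsection{Lower bounds}
Let $K$ be a cluster formed at time $\theta_K$, with $\theta_K=0$ for singletons. Put
\[
\Theta_K=\theta_K+b_K(\theta_K),\qquad\Delta^K_x=\theta_K-R_x(\theta_K)\ge0\quad(x\in K).
\]
If $K$ is left alone, it dies at time $\Theta_K$, and the radius of $x$ at time $\theta\ge\theta_K$ is $\min(\theta,\Theta_K)-\Delta_x^K$. We call $\Delta^K_x$ the \emph{lag} of $x$.

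Suppose that $K$ is formed from $K_1\ni u$ and $K_2\ni v$ along the edge $uv$, with $K_2$ active. Write $\Theta_i=\Theta_{K_i}$, and write $\Delta_x$ for the lags in $K_1$ and $K_2$. If $K_1$ is active, then the lags do not change and
\begin{equation}\label{aa}
2\theta_K=d_{uv}+\Delta_u+\Delta_v,\qquad\Theta_K=\Theta_1+\Theta_2-\theta_K .
\end{equation}
If $K_1$ is dead, then the lags in $K_1$ increase by $\theta_K-\Theta_1$, those in $K_2$ do not change, and
\begin{equation}\label{ad}
\theta_K=d_{uv}+\Delta_u+\Delta_v-\Theta_1,\qquad\Theta_K=\Theta_2 .
\end{equation}

We regard $K$ as a network, keeping only the tree of edges along which it was assembled. This does not change the growth on $K$. Let $\tau_K$ and $p^K_x$ refer to the process on this tree. Call a time interval \emph{coherent} for $K$ if, for any two paths crossing it, some path joins the starting point of the first to the endpoint of the second. An interval that contains a coherent interval is coherent.

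\begin{lem}\label{low}
For every cluster $K$:
\begin{itemize}
\item[(a)] for $\theta>\theta_K$, the probability that $[0,t(\theta)]$ is not coherent is negligible;
\item[(b)] for $\theta>\theta_K$, $P(\tau_K\le t(\theta))\le\e^{-2\beta(\Theta_K-\theta)+o(\beta)}$;
\item[(c)] for $\theta<\Theta_K$ and $x\in K$, $p^K_x(t(\theta))\ge\e^{-\beta\Delta^K_x-o(\beta)}$.
\end{itemize}
\end{lem}

By Harris' inequality, (a) and (c) imply that, for $\theta_K<\theta<\Theta_K$ and $r\in[t(\theta),2t(\theta)]$,
\begin{equation}\label{two}
P\big((x,0)\to(y,r)\text{ in }K\big)\ge\e^{-\beta(\Delta_x^K+\Delta_y^K)-o(\beta)} .
\end{equation}
Apply (b) and \eqref{two} to the final clusters, where $R_x=\Theta_K-\Delta^K_x$. This gives the lower bounds in Theorem \ref{finite} and its last assertion. It remains to prove the lemma.

\begin{proof}
The statements are clear for singletons. Assume them for $K_1$ and $K_2$ as above. Throughout, $\varepsilon>0$ is small.

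\smallskip\noindent\emph{A second moment estimate.}
Let $Z\subset K_1$ and $T=t(\theta')$. Let $t\ge3T$ be a constant multiple of $t(\theta_K+\varepsilon)$. Let $X$ count the arrows from $u$ to $v$ at times $r\in[T,2T]$ such that $Z\times\{0\}\to(u,r)$ in $K_1$ and $(v,r)\to K_2\times\{t\}$ in $K_2$. By \eqref{up} and (c), $p^{K_2}_v=\e^{-\beta\Delta_v+o(\beta)}$ on $[t/3,t]$. Hence
\[
E[X]=w_{uv}\,\e^{-\beta\Delta_v+o(\beta)}\int_T^{2T}P\big(Z\times\{0\}\to(u,r)\text{ in }K_1\big)\,{\rm d}r .
\]
Suppose that two arrows, at times $r<r'$, are counted. Then $K_1\times\{r\}\to(u,r')$ and $(v,r)\to K_2\times\{r'\}$. These two events depend only on the time interval $[r,r']$. Thus
\[
E[X(X-1)]\le\e^{o(\beta)}E[X]\,w_{uv}\int_0^Tp_u^{K_1}(r)p_v^{K_2}(r)\,{\rm d}r\le E[X]\,\e^{2\beta(\theta'-\theta_K)^++o(\beta)} .
\]
The last step uses \eqref{up} and $R_u(\theta_K)+R_v(\theta_K)=d_{uv}$. By Cauchy--Schwarz,
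\begin{equation}\label{bridge}
P(X\ge1)\ge E[X]\,\e^{-2\beta(\theta'-\theta_K)^+-o(\beta)} .
\end{equation}

\smallskip\noindent\emph{Proof of (a).}
Choose $\theta^-<\theta_K$ larger than $\theta_{K_1}$ and $\theta_{K_2}$, and also larger than $\Theta_1$ if $K_1$ is dead. Put $t^-=t(\theta^-)$ and $t^+=t(\theta_K+2\varepsilon)$. Divide time into cells of length $t^-$. With probability tending to one, the following four properties hold in $[0,t^+]$.
\begin{itemize}
\item[(i)] Every cell is coherent for $K_1$ and for $K_2$. This is (a) for these clusters.
\item[(ii)] Each active $K_i$ contains a path $\Gamma_i$ crossing $[0,t^+]$, by (b). If $K_1$ is dead, no path in $K_1$ crosses a cell. Indeed, by \eqref{up} and independence of disjoint time intervals, such a crossing has negligible probability.
\item[(iii)] No path makes $\lceil\beta\rceil$ consecutive stays shorter than $2t^-$, where a stay is the time between two uses of the edge $uv$. Indeed, by \eqref{upG}, each pair of short stays contributes to the first moment a factor at most
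\[
\e^{2\beta(R_u(\theta^-)+R_v(\theta^-)-d_{uv})+o(\beta)}\le\e^{-c\beta},\qquad c>0,
\]
while the choice of the first arrow contributes $\e^{O(\beta)}$.
\item[(iv)] If both clusters are active, the middle third of $[0,t^+]$ contains a path that crosses a cell in $K_1$ and then a cell in $K_2$. The same holds with $K_1$ and $K_2$ exchanged. To see this, take $Z=K_1$, $\theta'=\theta_K+\varepsilon$ and $t=3T$ above. By (c) and \eqref{aa}, $E[X]\ge\e^{2\beta\varepsilon-o(\beta)}$, so \eqref{bridge} gives $P(X\ge1)\ge\e^{-o(\beta)}$. The middle third contains of order $\e^{2\beta\varepsilon}$ disjoint windows of length $3T$.
\end{itemize}
By (ii) and (iii), every path crossing $[0,t^+]$ crosses a cell inside an active $K_i$ during the first third, and again during the last third. Take two crossing paths. By (i), we can switch from the first one to some $\Gamma_i$ during the first third. By (i) and (iv), we can then switch to the other $\Gamma_j$ if needed. During the last third we switch to the second path. So $[0,t^+]$ is coherent with probability tending to one.

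For $\theta>\theta_K+2\varepsilon$, the interval $[0,t(\theta)]$ contains exponentially many disjoint intervals of length $t^+$. This proves (a).

\smallskip\noindent\emph{Proof of (b).}
Take $\theta_K<\theta'<\theta$ and cover $[0,t(\theta)]$ by windows of length $t(\theta')$. If all windows are coherent and every two consecutive windows are crossed by a path, then the whole interval is crossed. So, up to a negligible term,
\[
P(\tau_K\le t(\theta))\le2\e^{2\beta(\theta-\theta')}P\big(\tau_{K_1}\le2t(\theta')\big)\,P\big(\tau_{K_2}\le2t(\theta')\big).
\]
Use (b) for $K_1$ and $K_2$, and let $\theta'\downarrow\theta_K$. The claim follows because $\Theta_K-\theta_K=\sum_i(\Theta_i-\theta_K)^+$.

\smallskip\noindent\emph{Proof of (c).}
For $\theta_K+\varepsilon<\theta<\Theta_K$, (a) and Harris' inequality give, up to a negligible term,
\[
p_x^K(t(\theta))\ge p^K_x(t(\theta_K+\varepsilon))\,P(\tau_K>t(\theta)).
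\]
The last factor tends to one by (b). So it is enough to bound the first factor. If $x$ belongs to an active $K_i$, use (c) for $K_i$. If $K_1$ is dead and $x\in K_1$, take $Z=\{x\}$, $\theta'=\Theta_1-\varepsilon$ and $t=t(\theta_K+\varepsilon)$. By \eqref{bridge}, by \eqref{two} for $K_1$, and by \eqref{ad},
\[
p_x^K(t)\ge\e^{\beta(2\Theta_1-2\varepsilon-d_{uv}-\Delta_x-\Delta_u-\Delta_v)-o(\beta)}=\e^{-\beta(\Delta_x^K+2\varepsilon)-o(\beta)} .
\]
Let $\varepsilon\downarrow0$.
\end{proof}

Since $G(x,x)$ is monotone in the rates, Theorem \ref{finite} has the following consequence.

\begin{cor}\label{mono}
Among generic networks, the final radii do not decrease when points are added, lengths are decreased, or the budget is increased.
\end{cor}

\section{Properties of the moat growth}\label{sec:moats}

\subsection{Shortening the edges}
For a connected generic network, let ${\rm dist}(x,y)$ be the length of a shortest path from $x$ to $y$. Put
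\[
D(x,y)=\min_{\text{paths from $x$ to $y$}}\ \sum_{uv\in\text{path}}(d_{uv}-R_u-R_v)^+,\qquad g(x,y)=R_x+R_y-D(x,y).
\]

\begin{lem}\label{dilate}
\emph{(i)} Multiply all lengths by $1-s$, where $0<s<1$, and keep the budget fixed. If the new network is generic, then $g(x,y)$ increases by at least $s\,{\rm dist}(x,y)$.

\emph{(ii)} If the network is a path $x_0,\dots,x_m$ of total length $L$, then $R_{x_0}+R_{x_m}\ge(m+1)\ell-L$.
\end{lem}

\begin{proof}
For $x,y\in K$ put $h_K(x,y)=2\Theta_K-\Delta^K_x-\Delta^K_y$. For a singleton this equals $\ell$. At a merging, \eqref{aa} and \eqref{ad} give
\begin{equation}\label{hK}
h_K(x,y)=\begin{cases}h_{K_1}(x,u)+h_{K_2}(v,y)-d_{uv}&x\in K_1,\ y\in K_2,\\
h_{K_i}(x,y)+2(\Theta_{3-i}-\theta_K)^+&x,y\in K_i .\end{cases}
\end{equation}
In a final cluster, $h_K(x,y)=R_x+R_y$ and $D(x,y)=0$. An edge between different final clusters has $d_{uv}>R_u+R_v$. Hence
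\begin{equation}\label{chain}
g(x,y)=\max\Big(\sum_{j=1}^Jh_{C_j}(x_j,y_j)-\sum_{j=1}^{J-1}d_{y_jx_{j+1}}\Big).
\end{equation}
The maximum is over distinct final clusters $C_1,\dots,C_J$ and points $x_j,y_j\in C_j$, with $x_1=x$ and $y_J=y$.

By \eqref{hK}, $h_K(x,y)$ is at least $\ell$ times the number of vertices on the path from $x$ to $y$ in the tree of $K$, minus the length of that path. Together with \eqref{chain}, this proves (ii).

For (i), consider the lengths $(1-\sigma)d$ with $\sigma\in[0,s]$. Up to finitely many points, $[0,s]$ splits into finitely many intervals on each of which the order of all mergings and deaths is fixed. On such an interval, $\theta_K$, $\Theta_K$ and the lags are affine in $\sigma$. By induction on \eqref{aa} and \eqref{ad}, the times $\theta_K$ and the lags are nonincreasing, and the times $\Theta_K$ are nondecreasing.

By \eqref{hK}, the derivative of $h_K(x,y)$ is then at least the original length of the tree path from $x$ to $y$. By \eqref{chain}, $g(x,y)-\sigma\,{\rm dist}(x,y)$ is nondecreasing on each interval, where ${\rm dist}$ refers to the original lengths. Finally, $g$ has no downward jump between intervals. Indeed, by Corollary \ref{mono} it is nondecreasing along the dense set of generic $\sigma$.
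\end{proof}

\subsection{The explosion threshold}
In a finite subset of $V$, once $R_x(\theta)\ge\|x-y\|$, the points $x$ and $y$ are in the same cluster and grow together. With Corollary \ref{mono}, this gives
\begin{equation}\label{lip}
\bar R_y(\ell)\ge\bar R_x(\ell)-\|x-y\| .
\end{equation}
So the $\bar R_x(\ell)$ are either all finite or all infinite. By ergodicity and monotonicity, they are a.s.\ finite for $\ell<\ell_c$ and a.s.\ infinite for $\ell>\ell_c$.

\begin{prop}\label{bounds}
We have $0<\ell_c<r_c$.
\end{prop}

\begin{proof}
\emph{Lower bound.} Give a tree $\mathcal T$ the weight $\ell|\mathcal T|-{\rm length}(\mathcal T)$, where $|\mathcal T|$ is its number of vertices. We claim that, for every cluster $K$ and every $Z\subset K$, some subtree of $K$ containing $Z$ has weight at least $2\Theta_K-\sum_{z\in Z}\Delta_z^K$.

This is clear for singletons. At a merging, use the edge $uv$ to join the trees obtained for $(Z\cap K_1)\cup\{u\}$ and $(Z\cap K_2)\cup\{v\}$, and apply \eqref{aa} or \eqref{ad}. The only exception is when $K_1$ is dead and $Z\cap K_1=\emptyset$. In that case use $K_2$ alone.

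Taking $Z=\{x\}$, we find a tree through $x$ of weight at least $2R_x\ge0$. So $\bar R_x<\infty$ if only finitely many trees through $x$ have nonnegative weight. Let $v_n$ be the volume of the unit ball. By the Mecke and Cayley formulas, the Palm expectation of the number of such trees with $m$ edges is
\[
\frac{(m+1)^{m-1}}{m!}\cdot\frac{(n!\,v_n)^m\big((m+1)\ell\big)^{nm}}{(nm)!}.
\]
This is summable when $\e\,n!\,v_n(\e\ell/n)^n<1$.

\emph{Upper bound.} Let $v$ be the volume of the shell $\{r_c-4\varepsilon\le\|z\|\le r_c+\varepsilon\}$, and let $v'=\max(1,v_n(r_c+\varepsilon)^n)$. Choose $\varepsilon>0$ so small that $4vv'<1$. Consider self-avoiding paths from a given point with $m$ steps of length at most $r_c+\varepsilon$, at least half of which lie in the shell. Their expected number is at most $(4vv')^{m/2}$.

There is a.s.\ an infinite self-avoiding path $x_0,x_1,\dots$ in $V$ with steps at most $r_c+\varepsilon$. By Borel--Cantelli, its first $m$ steps have total length at most $m(r_c-3\varepsilon/2)$ for large $m$. For $\ell=r_c-\varepsilon$, Lemma \ref{dilate}(ii) and Corollary \ref{mono} give $\bar R_{x_0}+\bar R_{x_m}\ge\varepsilon m/2$ for large $m$.

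Suppose that the radii $\bar R_x$ were finite. By \eqref{lip}, $z\mapsto\sup_x(\bar R_x-\|x-z\|)$ would be a finite, stationary, $1$-Lipschitz function on $\R^n$. Cover the ball of radius $L$ by a fixed number of balls of radius $cL$, with $c$ small. This shows that the maximum of the function on that ball is $o(L)$ in probability, which contradicts the previous bound. Hence $\ell_c\le r_c-\varepsilon$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

We show that, for large $\beta$, the process \eqref{rates} on $V$ dies out if $\ell<\ell_c$ and survives if $\ell>\ell_c$. With Proposition \ref{bounds}, this proves the theorem.

\subsection{Dense groups of points}
A group of $k$ nearby points has a lifetime containing a factor of order $k!$, which the moat growth does not see. We pay for this factor with extra points. For a unit cube $z$ of the integer grid, let $\nu_z$ be the number of points of $V$ in $z$. Given $\Lambda$, put $H_z=\nu_z\mathbf 1_{\{\nu_z>\Lambda\}}$. Call a point of $V$ \emph{heavy} if its cube has $H_z>0$, and \emph{light} otherwise. For a cube $Q$, let $|Q|$ be its volume and $3Q$ the concentric cube of triple side.

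\begin{lem}\label{donors}
Let $\varepsilon>0$, and let $1/\zeta$ be a positive integer. There are constants $\Lambda$ and $B$, a random family $\cQ$ of disjoint dyadic cubes, and a coupling of $V$ with independent Poisson processes $V_1$ and $V_2$ of intensities $1$ and $\varepsilon$, such that:
\begin{itemize}
\item[(i)] every light point belongs to $V_1$;
\item[(ii)] every heavy point lies in some $Q\in\cQ$, and each $Q\in\cQ$ satisfies $\sum_{z\subset Q}H_z\le|Q|$ and $\sum_{z\subset Q}H_z\log H_z\le2^nB|Q|$;
\item[(iii)] for $Q\in\cQ$, every cell of the grid of mesh $\zeta$ inside $3Q$ contains a point of $V_2$.
\end{itemize}
\end{lem}

\begin{proof}
Take $B$ large and $\log\Lambda\ge2^nB$. A dyadic cube $Q$ of side at least $1$ is \emph{crowded} if $\sum_{z\subset Q}H_z\log H_z\ge B|Q|$. Since $E[\e^{\frac12\nu_z\log\nu_z}]<\infty$, this has probability at most $\e^{-(B/2-C)|Q|}$, with $C$ absolute. By Borel--Cantelli, every crowded cube lies in a maximal one. Let $\cQ$ be the family of maximal crowded cubes. Then (ii) holds, because the parent of $Q\in\cQ$ is not crowded.

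Given $H_z=0$, the process $V\cap z$ is dominated by a Poisson process of intensity $1$. So (i) can be achieved with $V_1$ independent of $H$.

For (iii) we use the device of adding noise, as in \cite{LSS}. Define $p$ by $2p=1-\e^{-\varepsilon\zeta^n}$. For a cell $c$, let $Y_c=1$ if $c\subset3Q$ for some $Q\in\cQ$, or if an independent Bernoulli$(p)$ variable attached to $c$ equals $1$. Let $Y_c=0$ otherwise. Let $F$ be an event that prescribes $Y$ on finitely many cells other than $c$.

Suppose that $Q\in\cQ$. Set $H$ to $0$ in $Q$, and set the Bernoulli variables to $1$ in $3Q$. This removes only $Q$ from $\cQ$ and leaves $Y$ unchanged. The modified configuration is independent of the event that $Q$ is crowded. Since $P(H_z=0)\ge\e^{-1}$, it follows that
\[
P(Q\in\cQ,\,F)\le\e^{-(B/2-C)|Q|}\ \e^{|Q|}\,p^{-(3/\zeta)^n|Q|}\,P(F).
\]
At most $3^n$ dyadic cubes of each size satisfy $c\subset3Q$. Hence $P(Y_c=1\mid F)\le2p$ if $B$ is large. So $Y$ is dominated by the indicators of the cells occupied by a Poisson process $V_2$ of intensity $\varepsilon$. We build $V_2$ from $H$ and fresh randomness, so that it is independent of $V_1$.
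\end{proof}

\subsection{Extinction}
Let $0<\ell<\ell_c$. Choose $\ell_1>\ell$ and $\varepsilon>0$ with $\ell_1(1+\varepsilon)^{1/n}<\ell_c$. Then choose $s$ and $\theta_0$ so small that
\begin{equation}\label{slack}
2(1-3s)(\ell_1/2-\theta_0)>\ell .
\end{equation}
Finally choose $\zeta$ with $\zeta\sqrt n\le s\theta_0/8$, and apply Lemma \ref{donors}. By scaling, the radii $\bar R'_x$ defined from $V'=V_1\cup V_2$ with budget $\ell_1$ are a.s.\ finite.

In each cell as in Lemma \ref{donors}(iii), select one point of $V_2$ and call it a \emph{donor}. Put $\pi(x)=x$ if $x$ is light. If $x$ is heavy, let $\pi(x)$ be the donor in its cell.

Let $U\subset V$ be finite. Let $S\subset V'$ consist of the light points of $U$ and of all donors in $3Q$, for each $Q\in\cQ$ containing a heavy point of $U$. Run the growth on $S$ with budget $\ell_1$. For each such $Q$, the donors in $3Q$ and the points of $U\cap3Q$ lie in one cluster at time $\theta_0$. We now check (H1) and (H2).

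\smallskip\noindent\emph{Condition (H1).} Let $x,y\in U$ be in different clusters at time $\theta_0$. Then $\|\pi(x)-\pi(y)\|>2\theta_0$, and this distance differs from $\|x-y\|$ by at most $2\zeta\sqrt n$. So $\|x-y\|\ge\theta_0$, and the bound in (H1) holds with $\epsilon_{xy}=\e^{-s\beta\|x-y\|/2}$.

If $y$ is heavy and lies in $Q\in\cQ$, then $x\notin3Q$. The unit cube of $y$ then contains at most $|Q|\le\|x-y\|^n$ points. If $y$ is light, its unit cube contains at most $\Lambda$ points. Summing over unit cubes, we see that the sum of $\epsilon_{xy}$ over the points $y$ outside the cluster of $x$ tends to $0$ as $\beta\to\infty$. The convergence is uniform in $x$, $U$ and the environment.

\smallskip\noindent\emph{Condition (H2).} Let $K\subset U$ be a cluster at time $\theta_0$, and put $W_y=\sum_{x\in K}w_{yx}$. Suppose that each $y\in K$ has a recovery mark and no outgoing arrow during $[0,1/(1+W_y)]$. Then the process on $K$ is extinct at time $1$. This event has probability at least
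\[
\prod_{y\in K}\frac{\delta}{2\e(1+W_y)} .
\]
Let $k_z=|K\cap z|$. For $y\in z$ and $\beta\ge1$, we have $W_y\le X_z:=\sum_{z'}k_{z'}\e^{-{\rm dist}(z,z')}$, with the Euclidean distance between cubes. The inequality $k\log(1+X)\le k\log(1+k)+X$ gives
\[
\sum_{y\in K}\log(1+W_y)\le\sum_zk_z\log(1+k_z)+C|K| .
\]
Let $M$ be the number of light points of $K$ plus the total volume of the cubes of $\cQ$ that contain a heavy point of $K$. By Lemma \ref{donors}(ii), $|K|\le M$, and the probability above is at least $\e^{-(\beta\ell+C')M}$. Here $C'$ depends only on $n$, $\Lambda$ and $B$. The corresponding cluster of $S$ has at least $M$ points, so $b_K(\theta_0)\ge M(\ell_1/2-\theta_0)$. By \eqref{slack}, (H2) holds for all $\beta$ above a deterministic value.

\smallskip
Proposition \ref{uniform} now applies, with constants that do not depend on $U$. Letting $U\uparrow V$, we obtain for every $x\in V$
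\[
p_x\big(\e^{2\beta_1\theta_k}\big)\le3\,\e^{\beta_1(\bar R'_{\pi(x)}-\theta_k)}\longrightarrow0\qquad(k\to\infty).
\]
The process dies out. \qed

\subsection{Survival}
The next lemma turns explosion, which comes with no rate, into a statement about one large box.

\begin{lem}\label{box}
Let $\ell>\ell_c$, and let $\Theta_L$ be the stopping time of the growth on $V\cap[0,L]^n$. Then $\Theta_L/L\to\infty$ in probability.
\end{lem}

\begin{proof}
Take $\ell'\in(\ell_c,\ell)$, $s=1-\ell'/\ell$ and an integer $M\ge2$. Put $H=L/(2M)$. In the square $[L/4,3L/4]^2\times\{L/2\}^{n-2}$, draw $M$ horizontal segments of length $L/2$ at spacing $H$. Join them alternately at their right and left ends, to form a simple curve $\Gamma$. Choose points $z_0,\dots,z_J$ along $\Gamma$, from one end to the other, with $\|z_j-z_{j+1}\|\le1$ and $J\le ML$. Let $x_j$ be the point of $V$ nearest to $z_j$. Then
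\[
\|x_j-x_{j+1}\|\le Z_j:=2\|x_j-z_j\|+2 .
\]

Let $S$ be the set of points of $V$ within distance $H/20$ of $\Gamma$. Keep the edges of length at most $H/4$, and give the others infinite length. With probability tending to one as $L\to\infty$, all the $x_j$ and all the edges $x_jx_{j+1}$ belong to this network. We keep only the connected component that contains them. A path from $x_0$ to $x_J$ cannot jump between horizontal segments, so it must follow each of them. Hence ${\rm dist}(x_0,x_J)\ge ML/4$.

Fix $\rho>0$. Call $j$ \emph{good} if $x_j\in B(z_j,\rho)$ and the growth on $V\cap B(z_j,\rho)$ with budget $\ell'$ gives $x_j$ a radius at least $Z_j$. The expectation $E[Z_j\mathbf 1_{\{j\text{ not good}\}}]$ does not depend on $j$. Since $\ell'>\ell_c$, it tends to $0$ as $\rho\to\infty$, by Corollary \ref{mono} and dominated convergence.

For $H\ge20\rho$, Corollary \ref{mono} shows that the growth on $S$ with budget $\ell'$ satisfies
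\[
D(x_0,x_J)\le\sum_{j\text{ not good}}Z_j .
\]
Choose first $\rho$ and then $L$ large. By Markov's inequality, $g(x_0,x_J)\ge-sML/8$ with probability as close to one as we wish.

On this event, multiply all lengths by $1-s$. By Lemma \ref{dilate}(i), the new growth has $2\Theta\ge g(x_0,x_J)\ge sML/8$. Up to the overall factor $1-s$, it is the growth with the original lengths and budget $\ell$. By Corollary \ref{mono}, $2\Theta_L\ge sML/8$. Since $M$ is arbitrary, the lemma follows.
\end{proof}

Let $\ell>\ell_c$ and tile $\R^n$ with cubes of side $L$. Put $T=\e^{\beta(2\sqrt n+1)L}$ and fix a small $\varepsilon_0>0$. Call a cube \emph{good} if, given $V$, some path inside it crosses $[0,2T]$ with probability at least $1-\varepsilon_0$. Different cubes are good independently. By Lemma \ref{box} and the last assertion of Theorem \ref{finite}, we can fix $L$ so that, for all large $\beta$, a cube is good with probability close to one. As $n\ge2$, there is then a.s.\ an infinite self-avoiding sequence $C_0,C_1,\dots$ of good cubes, each sharing a face with the next.

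Condition on $V$. For $i,k\ge0$ with $i+k$ even, choose a path $\Gamma_{i,k}$ inside $C_i$ crossing $[kT,(k+2)T]$, if one exists. The choice uses only the arrows and marks inside $C_i$ during that interval. Declare the edge from $(i,k)$ to $(i\pm1,k+1)$ open if both paths exist and an arrow leads from the first to the second during $[(k+1)T,(k+2)T]$.

Two points in adjacent cubes are within distance $2\sqrt nL$. So, given the two paths, such an arrow is missing with probability at most $\exp(-\e^{\beta L})$. The open edges thus form an oriented percolation with a fixed range of dependence, in which each edge is open with probability at least $1-2\varepsilon_0-\exp(-\e^{\beta L})$. By \cite{LSS}, if $\varepsilon_0$ is small and $\beta$ is large, there is an infinite open path from $(0,0)$ with positive probability. It yields an infinite infection path starting in $C_0$. The process survives, and Theorem \ref{main} is proved. \qed

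\section{Extension of the results and perspective}\label{sec:ext}

\subsection{Extension to random rates on the lattice}
Attach to the edges of $\Z^n$, $n\ge2$, i.i.d.\ lengths $d_e$ with an atomless law on a bounded interval $[1,b]$. The lower end $1$ is only a normalization, since a shift of the lengths can be absorbed into $\lambda$. Consider the contact process with transmission rates $\lambda\e^{-\beta d_e}$ and recovery rate $1$, and let $\lambda_c(\beta)$ be its critical value. Define $\ell_c$ as before, from the moat growth on finite subsets of $\Z^n$.

\begin{thmbis}
As $\beta\to\infty$, $\ \beta^{-1}\log\lambda_c(\beta)\to\ell_c$.
\end{thmbis}

\begin{proof}
Finite subnetworks are a.s.\ generic. The inequality $\bar R_y\ge\bar R_x-b$ for neighbours replaces \eqref{lip}. For $\ell<\ell_c$, apply Proposition \ref{uniform} with $\pi$ the identity, a budget in $(\ell,\ell_c)$ and small $s,\theta_0$. The initial clusters are singletons and the degrees are bounded, so (H1) and (H2) hold for large $\beta$. Extinction follows as before.

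For $\ell>\ell_c$, the proof of Lemma \ref{box} applies with $\Gamma$ a lattice path, $x_j=z_j$ and $Z_j=b$. Only the links between cubes need a change. Split the arrows into two independent families of half rate, and use the first family for the paths $\Gamma_{i,k}$. After a time change by a factor $2$, these paths are governed by any budget in $(\ell_c,\ell)$ once $\beta$ is large. Take $T=\e^{\beta(2nb+1)L}$.

With probability tending to one, at least half of the unit intervals in $[(k+1)T,(k+2)T]$ contain no recovery mark in the two cubes. Condition on the marks and on the first family. In each such interval, the second family connects the two paths with probability at least $c(L)\e^{-2nbL\beta}$, independently over intervals. So each link is present with probability tending to one, and the comparison with oriented percolation goes through.
\end{proof}

\subsection{Open problems and perspectives}
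Theorem \ref{main} locates the threshold on the exponential scale. It does not describe the critical process at a fixed density. In particular, we do not prove that this process dies out, nor that it has the infinite randomness behaviour predicted in \cite{HIV}.

For $\ell_c<\ell<r_c$ the epidemic must cross links that are much slower than recovery. We expect the exponential order of its speed to be set by the first time $\theta$ at which the moat growth creates an infinite cluster.

Finally, it would be interesting to treat the individual-based logistic model proposed in \cite{BS}. There a site can carry many individuals, and the lifetime of a group of sites depends on the local competition as well as on the geometry.

\end{document}
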